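\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbb B}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{$\Per_n(0)$ is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the curve of quadratic rational maps with a critical point of exact period $n$ is irreducible for every $n$. This settles a long-standing problem about the curves introduced by Milnor and Rees. More generally, we prove irreducibility for bicritical maps of every degree, and for the hypersurface $\Per_n(0)$ in the moduli space of all rational maps of every degree. We deduce the asymptotic genus of the quadratic curves and a finiteness theorem for their points of bounded degree.
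\end{abstract}

\maketitle

\section{Introduction}

A rational map of degree $d\ge2$ is \emph{bicritical} if it has exactly two critical points. Every quadratic map is bicritical. Let $V_{d,n}$ be the curve of conjugacy classes of pairs $(f,\omega)$, where $f$ is bicritical of degree $d$ and $\omega$ is a critical point of exact period $n$.

The curves $V_{2,n}$ are the slices through which Milnor \cite{M93} and Rees \cite{Rees} studied quadratic rational maps. Forgetting the marking maps $V_{2,n}$ onto Milnor's curve $\Per_n(0)$. Kiwi and Rees \cite{KR} counted hyperbolic components by intersecting such curves. Using that count, Kiwi \cite{K25} computed the Euler characteristic of $V_{2,n}$. The most basic question, whether $V_{2,n}$ is connected, has remained open; see \cite{Ram} and the introduction of \cite{K25}.

\subsection*{Previous results}
Stimson \cite{St} studied the punctures of $V_{2,n}$ and the curves of small period. Ramadas \cite{Ram} proved that $V_{2,n}$ is irreducible over $\C$ provided the $n$th Gleason polynomial is irreducible over $\Q$. That hypothesis is itself an open problem. Computer calculations of Doyle, Fili and Tobin verify it for $n\le19$, which gives irreducibility in that range \cite{Ram}. Ramadas and Silversmith \cite{RS} identified $V_{d,4}$ for all $d$, and $V_{2,5}$. For related families, Arfeux and Kiwi \cite{AK} proved irreducibility of the periodic curves of cubic polynomials, and Buff, Epstein and Koch \cite{BEK} treated cubic polynomials and quadratic rational maps with a prefixed critical point.

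\subsection*{New results}

\begin{mainthm}\label{A}
For all $d\ge2$ and $n\ge1$, the curve $V_{d,n}$ is irreducible over $\C$.
\end{mainthm}

\begin{mainthm}\label{B}
For all $d\ge2$ and $n\ge1$, the variety of pairs $(f,\omega)$, where $f$ is any rational map of degree $d$ and $\omega$ is a critical point of exact period $n$, is irreducible. In particular, the hypersurface $\Per_n(0)$ in the moduli space $\mathcal M_d$ is irreducible.
\end{mainthm}

\begin{maincor}\label{C}
Let $X_{d,n}$ be the smooth compactification of $V_{d,n}$.
\begin{enumerate}
\item For $n\ge5$, the gonality of $X_{d,n}$ is at least $n-3$. If $e\ge1$ and $n\ge 2e+4$, then $V_{d,n}$ has only finitely many points of degree at most $e$ over any given number field.
\item With $\phi$ denoting Euler's function, the genus of $X_{2,n}$ is
\[
\Bigl(\frac7{72}-\frac1{16}\sum_{q\ge3}\frac{\phi(q)}{(2^q-1)^2}\Bigr)\,n2^n+O(2^n).
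\]
\end{enumerate}
\end{maincor}

\subsection*{Method}
Let $X$ be a compact, possibly disconnected, Riemann surface, and let $Z\subset X$ be a finite set meeting every component. Consider $1$-forms with at most simple poles on $Z$ and no other poles. Each component of $X$ imposes one linear relation on their residues. So if the residue vectors span a subspace of codimension at most one in $\C^Z$, then $X$ is connected.

We construct enough such forms explicitly. The derivative of $f^{n-1}$ at the critical value is a product with one factor for each point of the critical orbit. It defines a $1$-form $\eta$ whose order at the punctures can be computed. Each factor is large at every puncture, so we may divide $\eta$ by any subset of the factors. This gives exponentially many forms, and elementary linear algebra shows that they suffice.

For $d=2$, the order of $\eta$ at the punctures (Proposition~\ref{punct}(iii)) is equivalent to the Main Lemma of Kiwi \cite{K25}. We prove it for all $d$. We follow his idea of reducing to transversality for a parabolic and a polynomial rescaling limit, but replace the structure theory of \cite{K14} by a direct argument. The parabolic limit goes back to Stimson and Rees; see \cite{St,KR,E00}. The use of these forms to prove connectedness is the main new idea. The proofs of Theorems~\ref{A} and~\ref{B} are self-contained apart from textbook facts.

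Throughout, $d$ is the degree and $\dd$ is the exterior derivative.

\section{Coordinates and transversality}\label{sec2}

Put the marked critical point of a bicritical map $f$ at $\infty$ and the other at $0$. Then $f(z)=M(z^d)$ with $M\in\PGL_2(\C)$, and this form is unique up to conjugation by scalings $z\mapsto\lambda z$. The point $\infty$ is fixed exactly when $M$ is affine. Otherwise
\begin{equation}\label{abc}
f(z)=a+\frac b{z^d-c},\qquad b\ne0,
\end{equation}
and $\infty$ has period $2$ exactly when $c=a^d$. This proves Theorem~\ref{A} for $n\le2$.

Write $z_i=f^i(\infty)$. If $c\ne a^d$, a unique scaling makes $z_2-z_1=b/(a^d-c)$ equal to $1$. The map becomes
\begin{equation}\label{ar}
f(z)=a+\frac r{z^d-a^d+r},\qquad (a,r)\in\C\times\C^*,
\end{equation}
with $z_1=a$ and $z_2=a+1$. For $n\ge3$ we therefore regard $V=V_{d,n}$ as a subset of $\C\times\C^*$. The curve $V_{d,3}$ is given by $r=a^d-(a+1)^d$, so it is irreducible.

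Parts (a) and (b) of the next lemma use the contraction argument of Thurston and Epstein \cite{DH93,E99}. Part (c) is Gleason's argument \cite[Expos\'e XIX]{DH}.

\begin{lemma}\label{trans}
Let $g$ be bicritical of degree $d$. Let $y_1,\dots,y_m\in\C$ be distinct, with $y_1$ a critical value and $g(y_i)=y_{i+1}$ for $i<m$. Put $t_i=(g^{m-i})'(y_i)$.
\begin{enumerate}
\item[(a)] If $g(y_m)=y_1$, then $\sum t_iy_i^k\ne0$ for some $k\in\{0,1,2\}$.
\item[(b)] If $g(y)=y+O(1)$ at $\infty$ and $g(y_m)\in\{y_1,\infty\}$, then $\sum t_i\ne0$.
\item[(c)] If $g$ is a polynomial and $g(y_m)=y_1$, then $\sum t_i\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (c) we may assume $g(y)=y^d+v$. Then $v$ is an algebraic integer, since $g^m(0)$ is a monic integer polynomial in $v$. So $\sum t_i$ is $1$ plus $d$ times an algebraic integer, and is nonzero.

Suppose that (a) or (b) fails. Consider the quadratic differential
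\[
Q=\sum_{i=1}^m\frac{t_i}{y-y_i}\,\dd y^2,
\]
which is nonzero because $t_m=1$. At $\infty$ it is holomorphic in case (a), and has at most a double pole in case (b).

We claim that $g_*Q=Q$. Recall that $g_*Q$ has at most a simple pole at $w$ if $Q$ has at most simple poles on $g^{-1}(w)$. Since $t_i=g'(y_i)t_{i+1}$, the difference $Q-g_*Q$ is holomorphic at every point of $\C$ that is not a critical value. In case (b), the inverse branch of $g$ fixing $\infty$ has the form $y+O(1)$, so it preserves the coefficient of the double pole. Thus in both cases $Q-g_*Q$ has at most simple poles, located at the two critical values and $\infty$. A nonzero quadratic differential on the sphere has at least four poles, counted with multiplicity. This proves the claim.

It follows that the nonnegative density $g_*|Q|-|g_*Q|$ has integral
\[
\int_{|g(y)|<R}|Q|-\int_{|y|<R}|Q|
\]
over the disc of radius $R$. In case (a) this tends to $0$ as $R\to\infty$, because $Q$ is integrable. In case (b) it is at most $\int_{R\le|y|\le R+O(1)}|Q|=O(1/R)$. So the density vanishes, and the $d$ terms defining $g_*Q$ have the same argument almost everywhere.

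Let $\sigma$ generate the deck group of $g$, which is cyclic of order $d$. The meromorphic function $\sigma^*Q/Q$ is positive almost everywhere, hence constant. So $\sigma$ permutes the poles of $Q$. Since $\sum t_i=0$ and $t_m=1$, we have $m\ge2$ and $t_{m-1}=g'(y_{m-1})\ne0$. Thus $y_{m-1}$ is a noncritical pole, and $\sigma(y_{m-1})$ is a second pole mapped to $y_m$. But the poles lie among $y_1,\dots,y_m$ and, in case (b), $\infty$. Of these points only $y_{m-1}$ maps to $y_m$, a contradiction.
\end{proof}

\begin{lemma}\label{smooth}
\begin{enumerate}
\item[(a)] In a holomorphic family of rational maps having $\infty$ as a critical point, the locus where $\infty$ has exact period $n$ is open and closed in $\{f^n(\infty)=\infty\}$.
\item[(b)] If $f$ is bicritical and its critical point $\infty$ has exact period $n$, then the function $M\mapsto1/(M\circ f)^n(\infty)$ has nonzero differential at the identity of $\PGL_2(\C)$.
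\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $\infty$ has exact period $k$ for one map. For nearby maps, the $k$th iterate contracts a small disc about $\infty$ into itself. If $\infty$ is periodic for such a map, its period therefore divides $k$, and by continuity it equals $k$.

(b) Choose a coordinate in which the cycle $y_1,\dots,y_n$ is finite. The derivative of the $n$th image of the critical point along the vector field $y^k\partial_y$, for $k=0,1,2$, is $\sum t_iy_i^k$. Apply Lemma~\ref{trans}(a).
\end{proof}

From now on $n\ge3$. Put $u=1/z_n$. Conjugation by scalings preserves the equation $u=0$. So Lemma~\ref{smooth} shows that $V$ is a smooth closed algebraic curve in $\C\times\C^*$, locally defined by $u=0$, with $\dd u\ne0$ along $V$. Let $X$ be its smooth compactification. The points of $X\setminus V$ are the \emph{punctures}. Every component of $X$ contains one. We must show that $X$ is connected.

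\section{The form $\eta$}

For a $2$-form $\Theta$, let $\Theta/\dd u$ denote the restriction to $V$ of any $1$-form $\vartheta$ with $\dd u\wedge\vartheta=\Theta$. Let $\Delta$ be the derivative of $w\mapsto1/f^{n-1}(w)$ at $w=z_1$, and define
\[
\eta=\Delta\,\frac{\dd a\wedge\dd r}{\dd u}.
\]
With $c=a^d-r$, the chain rule gives, on $V$,
\[
\Delta=\frac{d\cdot z_{n-1}^{d-1}}r\prod_{i=1}^{n-2}\frac{-d\cdot r\,z_i^{d-1}}{(z_i^d-c)^2}.
\]
Since the period is exactly $n$, the functions $z_1,\dots,z_{n-1}$ are regular on $V$, and $z_i^d\ne c$ for $i\le n-2$. Therefore
\begin{equation}\label{unit}
\frac{\eta}{(z_1\cdots z_{n-1})^{d-1}}\quad\text{is holomorphic and nowhere zero on }V.
\end{equation}
No $z_i$ vanishes identically on a component, by part (ii) of the proposition below.

Fix a puncture with local parameter $t$. For a meromorphic function $\varphi$ put $|\varphi|=\exp(-\operatorname{ord}_t\varphi)$, and for a $1$-form put $\|\varphi\,\dd t/t\|=|\varphi|$. A form $\vartheta$ is holomorphic at the puncture if and only if $\|\vartheta\|<1$.

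\begin{proposition}\label{punct}
At a puncture, let $N=\max(1,|a|,|r|^{1/(d-1)})$. Then
\begin{enumerate}
\item[(i)] $|r|<N^d$;
\item[(ii)] $|z_i|\ge N$ for $1\le i\le n-1$;
\item[(iii)] $\|\eta\|=N^d$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sec5}. First we deduce Theorem~\ref{A} from it.

\section{Proof of Theorem~\ref{A}}

We may assume $n\ge4$.

\subsection{Forms with poles on a hyperplane section}
The map $(a,r)\mapsto[1:a:\dots:a^{d-1}:r]$ embeds $V$ in $\PP^d$ and extends to $X$. A general hyperplane has equation $r=h(a)$, with $h$ a polynomial of degree $d-1$. A general $h$ has the following properties.
\begin{enumerate}
\item[(H1)] The hyperplane is transverse to $V$. It avoids the images of the punctures and of the zeros of $z_1,\dots,z_{n-1}$.
\item[(H2)] The polynomial $h$ has simple roots and is coprime to $(a+1)^d-a^d$. If $h_0$ is its leading coefficient, the first $n$ iterates of $0$ under $\xi\mapsto h_0/(h_0+d\cdot\xi)$ are finite.
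\end{enumerate}
The last condition holds for $h_0>0$, hence for all but finitely many $h_0$.

Fix such an $h$ and let $Z=V\cap\{r=h(a)\}$. A hyperplane meets every projective curve, so by (H1) the set $Z$ meets every component of $X$. Also by (H1), $|r-h(a)|=N^{d-1}$ at every puncture. Define
\[
\vartheta_0=\frac{r\,\eta}{(z_1z_2)^{d-1}\,(r-h(a))},
\]
and consider all forms
\begin{equation}\label{forms}
\vartheta=\frac{G(a)}{z_3^{e_3}\cdots z_{n-1}^{e_{n-1}}}\,\vartheta_0,
\qquad 0\le e_i\le d-1,\qquad G\in\C[a],\quad \deg G\le d-3+\sum e_i.
\end{equation}
By \eqref{unit}, these are holomorphic on $V\setminus Z$ and have at most simple poles on $Z$. The residue of $\vartheta_0$ at each point of $Z$ is nonzero. At a puncture, Proposition~\ref{punct} gives
\[
\|\vartheta\|\le N^{d-3}\,\frac{|r|\,N^d}{N^{2(d-1)}N^{d-1}}=\frac{|r|}{N^d}<1 .
\]
So the forms \eqref{forms} are holomorphic on $X\setminus Z$.

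By the residue theorem, each component of $X$ imposes a linear relation on their residue vectors in $\C^Z$. These relations are independent, because their supports are disjoint and nonempty. Theorem~\ref{A} therefore follows from the next statement.

\begin{proposition}\label{span}
The functions $G(a)\prod z_i^{-e_i}$ occurring in \eqref{forms} span a subspace of codimension at most one in $\C^Z$.
\end{proposition}

\subsection{Degrees}
For the rest of this section substitute $r=h(a)$, so that $z_1,\dots,z_n$ become rational functions of $a$. They satisfy
\[
z_{i+1}=a+\frac h{\Psi_i},\qquad \Psi_i=z_i^d-a^d+h .
\]
If $z_i-a\to\xi$ as $a\to\infty$, then $z_{i+1}-a\to h_0/(h_0+d\cdot\xi)$. So by (H2), $z_i=a+O(1)$ at infinity for $i\le n$. In lowest terms, $z_i$ thus has a numerator of some degree $k_i$ and a denominator of degree $k_i-1$.

The function $\Psi_i$ has $d(k_i-1)$ finite poles and is $O(a^{d-1})$ at infinity. So it has at most $dk_i-1$ finite zeros, and
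\[
k_{i+1}\le dk_i .
\]
By (H2), $\Psi_2$ is a polynomial of degree $d-1$ coprime to $h$, so $k_3=d$. At each of the $d-1$ roots of $h$ we have $z_3=a$, hence $\Psi_3=0$. These zeros cancel in $h/\Psi_3$, so
\[
k_4\le d^2-(d-1)\le d^2-1.
\]
Put $m_j=d-3+(d-1)(k_3+\dots+k_j)$. Then
\begin{equation}\label{deg}
k_{j+1}\le m_j+2\qquad(3\le j\le n-1).
\end{equation}
Indeed $m_3=d^2-3$, and inductively $k_{j+1}\le(d-1)k_j+k_j\le(d-1)k_j+m_{j-1}+2=m_j+2$.

The points of $Z$ have distinct $a$-coordinates, and these are poles of $z_n$. Hence
\begin{equation}\label{Z}
\#Z\le k_n-1\le m_{n-1}+1 .
\end{equation}

\subsection{Proof of Proposition~\ref{span}}
Let $\cP_m$ be the space of polynomials in $a$ of degree at most $m$, with $\cP_{-1}=0$. If $A$ and $B$ are coprime of degrees $k$ and $k-1$, then
\begin{equation}\label{syl}
A\cP_m+B\cP_{m+1}=\cP_{m+k}\qquad\text{whenever }k\le m+2 .
\end{equation}
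Indeed, the two summands intersect in $AB\cP_{m-k+1}$, so their sum has dimension $(2m+3)-(m-k+2)=m+k+1$.

List $z_3,\dots,z_{n-1}$ in order, each repeated $d-1$ times, as fractions $A_1/B_1,\dots,A_L/B_L$ in lowest terms. Put $\delta_l=d-3+\sum_{j\le l}\deg A_j$, so that $\delta_L=m_{n-1}$. Then
\begin{equation}\label{step}
\deg A_1=\delta_0+3,\qquad \deg A_{l+1}\le\delta_l+2\quad(1\le l<L).
\end{equation}
For the repeated copies of $z_3$ the inequality holds because $\delta_l\ge2d-3$. For the later terms it follows from \eqref{deg}.

Let $W_l\subset\cP_{\delta_l}$ be the span of the polynomials
\[
G\prod_{j\in I}B_j\prod_{j\le l,\ j\notin I}A_j,\qquad I\subset\{1,\dots,l\},\quad \deg G\le\#I+d-3 .
\]
Define $E_l\subset\cP_{\delta_l+1}$ in the same way, with $d-2$ in place of $d-3$. Then $W_0=\cP_{d-3}$, $E_0=\cP_{d-2}$, and
\[
W_{l+1}=A_{l+1}W_l+B_{l+1}E_l,\qquad
E_{l+1}\supset A_{l+1}E_l+B_{l+1}(E_l+aE_l).
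\]
By \eqref{syl}, \eqref{step} and induction, $E_l=\cP_{\delta_l+1}$ for all $l$.

We claim that $W_l$ has codimension at most one in $\cP_{\delta_l}$. For $l=1$, the sum $A_1\cP_{d-3}+B_1\cP_{d-2}$ is direct, so it has codimension one in $\cP_{2d-3}$. For $l\ge1$, \eqref{syl} and \eqref{step} give
\[
A_{l+1}\cP_{\delta_l}+B_{l+1}E_l=\cP_{\delta_{l+1}} .
\]
Replacing $\cP_{\delta_l}$ by $W_l$ lowers the dimension of the left side by at most one. This proves the claim.

By \eqref{Z}, evaluation $\cP_{\delta_L}\to\C^Z$ is onto. So the image of $W_L$ has codimension at most one. The functions in Proposition~\ref{span} span $W_L/(A_1\cdots A_L)$, and by (H1) no $A_l$ vanishes on $Z$. This proves Proposition~\ref{span}, and with it Theorem~\ref{A}. \qed

\section{Proof of Proposition~\ref{punct}}\label{sec5}

If $N>1$, then $|r|\le N^{d-1}<N^d$. If $N=1$, then $(a,r)$ has a limit in $\C^2$ at the puncture. This limit has $r=0$, because $V$ is smooth and closed in $\C\times\C^*$. This proves (i).

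Let $\LL$ be the completion of the field of Puiseux series in $t$. It is algebraically closed, with residue field $\C$. The puncture defines a map \eqref{ar} over $\LL$ for which $\infty$ has exact period $n$. Write $\bar x$ for the residue of $x$. Write $x\equiv x'$ if $|x-x'|<1$, and $x\sim x'$ if $x/x'\equiv1$. Let $D(w,\varepsilon)$ be the closed disc of centre $w$ and radius $\varepsilon$. Put $\BB=D(0,1)$ and $U=\{|y|<1\}$.

A \emph{similarity} on $D(w,\varepsilon)$ is a convergent series $\sum c_k(y-w)^k$ with $|c_k|\varepsilon^k<|c_1|\varepsilon$ for all $k\ge2$. It multiplies distances by its \emph{ratio} $|c_1|$, its image is $D(c_0,|c_1|\varepsilon)$, and its derivative is everywhere $\sim c_1$. Compositions of similarities, and their restrictions to subdiscs, are similarities.

\subsection{A normal form}
We first show that $|a|=N$. In the coordinate $\xi=z-a$ the map is
\[
\xi\longmapsto\frac r{r+(a+\xi)^d-a^d},
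\]
and the orbit of $\xi=0$ must reach $\infty$. Suppose $|a|<N$. If $N>1$, then $|r|=N^{d-1}$, and the map sends $\BB$ into itself. If $N=1$, then $|a|,|r|<1$, and the map sends each of the sets $\{|\xi|\le|r|\}$ and $\{|\xi|=1\}$ into the other. Both cases are impossible.

With $z=ax$, the fixed point equation is $(x-1)(x^d-1+r/a^d)=r/a^{d+1}$. By (i), it reduces to $(x-1)(x^d-1)=0$. So $f$ has a fixed point $\lambda\sim a$, and $|\lambda|=N$. In the notation \eqref{abc}, define $\rho$ and $\mu$ by the first two of the equations
\begin{equation}\label{lmr}
a=\lambda(1+\rho),\qquad c=\lambda^d(1-d\cdot\mu\rho),\qquad b=-d\cdot\mu\rho^2\lambda^{d+1}.
\end{equation}
The third is the fixed point equation $b=(\lambda-a)(\lambda^d-c)$. Since $b\ne0$, we have $0<|\rho|<1$ and $\mu\ne0$. The coordinate $y=\lambda/(z-\lambda)$ conjugates $f$ to
\[
F(y)=\beta+\mu J(y),\qquad \beta=\frac1\rho,\qquad J(y)=\frac{d\cdot y^d}{(y+1)^d-y^d}.
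\]
The marked cycle is $y_0=0,\ y_1=\beta,\ \dots,\ y_n=0$. It avoids the fixed point $y=\infty$.

The map $J$ has complex coefficients. It has critical points $0$ and $-1$, its finite poles are simple, and $J(y)=y+O(1)$ at $\infty$. Expanding $J$ at points of $\PP^1(\C)$ gives the following facts.
\begin{enumerate}
\item[(J1)] If $|w|>1$, then $J$ is a similarity of $D(w,1)$ onto itself, with $J'\equiv1$.
\item[(J2)] Let $w\in\BB\setminus\{0\}$ satisfy $J(w)\ne\infty$ and $w\not\equiv-1$. Then $|J'(w)|=|w|^{d-1}$ if $w\in U$; $|J'(w)|=|w-\bar w|^{-2}>1$ if $\bar w$ is a pole of $J$; and $|J'(w)|=1$ otherwise. The map $J$ is a similarity on $D(w,\varepsilon)$, provided that $\varepsilon|J'(w)|<1$ and, when $w\in U$, that $\varepsilon<|w|$.
\item[(J3)] For $y,y'\in U$ with $y\neq0$, we have $J(y)\sim d\cdot y^d$ and
\[
|J(y)-J(y')|\le\max(|y|,|y'|)^{d-1}|y-y'|.
\]
\end{enumerate}

As long as $y_1,\dots,y_{k-1}\notin\BB$, (J1) gives
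\[
|y_k-\beta(1+\mu+\dots+\mu^{k-1})|\le\max(1,|\mu|)^{k-1}.
\]
If $|\mu|\ne1$ or $\mu\equiv1$, then $|1+\dots+\mu^{k-1}|=\max(1,|\mu|)^{k-1}$. Since $|\beta|>1$, the orbit would then never return to $\BB$. Hence
\[
|\mu|=|1-\mu|=1 .
\]
Let $q$ be the first positive time with $y_q\in\BB$. The same estimate shows that $\mu^q\equiv1$. Put $\kappa=\beta/(1-\mu)$. Then $|\kappa|>1$ and
\begin{equation}\label{F}
F(y)=\kappa+\mu\,(J(y)-\kappa).
\end{equation}

\subsection{The first return map, and proof of (ii)}
Let $R$ be the first return map of $F$ to $\BB$, where it is defined. Let $w_0=0,w_1,\dots,w_\nu=0$ be the $R$-orbit of $0$, of exact period $\nu$. Let $l_i$ be the return time of $w_i$. By (J1),
\[
\varphi_i(y)=F^{l_i-1}(\beta+\mu y)
\]
is a similarity of ratio $1$ from $D(J(w_i),1)$ onto $\BB$. At every $y\in\BB$ with $J(y)\in D(J(w_i),1)$, the return time is $l_i$ and $R(y)=\varphi_i(J(y))$.

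If $\bar w_i$ is not a pole of $J$, then $D(J(w_i),1)=\BB$, so $\varphi_i=\varphi_0$ and $l_i=q$. Since $\varphi_0'\equiv\mu^q\equiv1$, we have $\varphi_0(y)\equiv y+\alpha$ for some $\alpha\in\C$. Put $g=J+\alpha\in\C(y)$. For such $i$,
\[
\bar w_{i+1}=g(\bar w_i),\qquad R'(w_i)\equiv g'(\bar w_i).
\]
As $(w_i)$ is periodic, the $g$-orbit of each $\bar w_i$ is either periodic or reaches the fixed point $\infty$. In particular it is finite.

The fixed point $\infty$ of $g$ has multiplier $1$. By Fatou's theorem its parabolic basin contains a critical point, whose orbit is infinite \cite[\S10]{Mbook}. This critical point is not $0=\bar w_0$, so it is $-1$. Hence $w_i\not\equiv-1$ for all $i$. It follows that $|y_k+1|=\max(1,|y_k|)$ for all $k$. Since $z_k=\lambda(y_k+1)/y_k$, we obtain (ii).

\subsection{A formula for $\eta$}
Regard \eqref{lmr} as a change of variables in $\C^3$. Expanding its Jacobian determinant gives
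\[
\dd a\wedge\frac{\dd b}b\wedge\dd c=d\cdot(1-\mu^{-1})\,\lambda^d\,\dd\lambda\wedge\dd\mu\wedge\dd\rho .
\]
Introduce $p$ and $r$ by $b=p^2r$ and $c=a^d-pr$. Then the chart \eqref{ar} is $\{p=1\}$, and the left side equals $-\dd a\wedge\dd p\wedge\dd r$. Contract both sides with the scaling vector field $\lambda\partial_\lambda=a\partial_a+p\partial_p+(d-1)r\partial_r$, and restrict to $p=1$. This gives
\[
\dd a\wedge\dd r=d\cdot(1-\mu^{-1})\lambda^{d+1}\,\dd\mu\wedge\dd\rho
=d\cdot\frac{(1-\mu)^2}{\mu}\rho^2\lambda^{d+1}\,\dd\mu\wedge\dd\kappa .
\]
Our Puiseux series are algebraic over the function field of the curve, hence convergent. So $(\mu,\kappa)$ are local coordinates on the chart at points of $V$ near the puncture.

Along $V$ we have $\dd y_n=\lambda\,\dd u$. The derivative of $y$ with respect to $z$ at $z_1$ is $-1/(\lambda\rho^2)$, so
\[
\Delta=-(F^{n-1})'(y_1)/(\lambda\rho)^2.
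\]
None of $y_1,\dots,y_{n-1}$ is critical. Differentiating \eqref{F} along the orbit, with $\kappa$ fixed, gives
\[
\mu\,\frac{\partial y_n}{\partial\mu}=(F^{n-1})'(y_1)\,T,\qquad
T=\sum_{k=1}^n\theta_k,\qquad \theta_k=\frac{y_k-\kappa}{(F^{k-1})'(y_1)} .
\]
Combining these formulas,
\[
T\,\eta=-d\cdot(1-\mu)^2\lambda^d\,\dd\kappa .
\]
Since $|\kappa|\ne1$, we have $\|\dd\kappa\|=|\kappa|$. So (iii) is equivalent to $|T|=|\kappa|$.

We group the terms of $T$ by returns to $\BB$. If $y_k\in\BB$, then $y_k-\kappa\sim-\kappa$. Working backwards from the next return, (J1) and \eqref{F} give $|y_k-\kappa|=|\kappa|$ for all $k$. So for $y_k\notin\BB$,
\[
\frac{\theta_{k+1}}{\theta_k}=\frac{J(y_k)-\kappa}{(y_k-\kappa)J'(y_k)}\equiv1 .
\]
Put $\tau_i=1/(R^{i-1})'(w_1)$ for $1\le i\le\nu$. If $y_k=w_i$, then $\theta_k\sim-\kappa\mu^{1-q}\tau_i$. Since the residue field has characteristic zero, we obtain
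\[
T=-\kappa\mu^{1-q}S,\qquad S=\sum_{i=1}^\nu S_i,\qquad S_i\sim l_{i-1}\tau_i .
\]
It remains to prove that $|S|=1$.

\subsection{Proof that $|S|=1$}
Let $m\ge1$ be the least index such that $\bar w_m$ is $0$ or a pole of $J$. The points $\bar w_1,\dots,\bar w_m$ are distinct. For $i\le m$ we have $|\tau_i|=1$ and $l_{i-1}=q$. By Lemma~\ref{trans}(b),
\begin{equation}\label{first}
S_1+\dots+S_m\equiv C:=q\sum_{i=1}^m\frac1{(g^{i-1})'(\bar w_1)}\ne0 .
\end{equation}
We shall use repeatedly that a periodic point of a map which strictly decreases distances is fixed.

If $\bar w_m=0$, then by (J2) and (J3) the map $R^m$ sends $U$ into itself and strictly decreases distances. So $\nu=m$, and we are done.

Assume now that $\bar w_m$ is a pole. Since $|\tau_{i+1}|=|\tau_i|/|J'(w_i)|$, we have $|\tau_{m+1}|<1$. If $|\tau_i|<1$ for all $m<i\le\nu$, we are again done by \eqref{first}. Otherwise let $s$ be the least index with
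\[
m<s<\nu\qquad\text{and}\qquad|\tau_{s+1}|\ge1 .
\]
Then $|\tau_i|<1$ for $m<i\le s$. By (J2), $w_s\in U\setminus\{0\}$ and $|\tau_{s+1}|=|\tau_s|/|w_s|^{d-1}$. Define
\[
D_0=D(0,|w_s|),\qquad D_i=D(w_i,\varepsilon_i),\quad \varepsilon_i=|w_s|^d/|\tau_i|\qquad(1\le i\le s).
\]
We have $\varepsilon_s=|w_s|/|\tau_{s+1}|\le|w_s|<1$, so $D_s\subset D_0$.

\smallskip
\noindent\emph{Claim. For $1\le i<s$ we have $\varepsilon_i<1$ and $0\notin D_i$, and $R$ is a similarity from $D_i$ onto $D_{i+1}$.}
\smallskip

We use downward induction on $i$. Note that $\varepsilon_i|J'(w_i)|=\varepsilon_{i+1}<1$. So the claim for $i$ follows from (J2), unless $w_i\in U$ and $\varepsilon_i\ge|w_i|$.

Suppose that this happens. Then $\varepsilon_{i+1}\ge|w_i|^d=|w_{i+1}-w_1|$, so $w_1\in D_{i+1}$. By induction, $R^{s-i-1}$ is a similarity from $D_{i+1}$ onto $D_s$, of ratio $|\tau_{i+1}|/|\tau_s|$. Evaluating it and its derivative at $w_1$ gives
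\[
w_{s-i}\in D_s\subset D_0,\qquad |\tau_{s-i}|=|\tau_s|/|\tau_{i+1}| .
\]
Since $w_{s-i}\in U$, we have $s-i>m$. Moreover,
\[
|\tau_{s-i+1}|=\frac{|\tau_{s-i}|}{|w_{s-i}|^{d-1}}\ge\frac{|\tau_s|}{|\tau_{i+1}|\,|w_s|^{d-1}}=\frac{|\tau_{s+1}|}{|\tau_{i+1}|}\ge1 .
\]
This contradicts the minimality of $s$, and proves the claim.

\smallskip
On $D_0$ we therefore have $R^s=\psi\circ J$, where $\psi=R^{s-1}\circ\varphi_0$ is a similarity of ratio $1/|\tau_s|$ from $D(0,|w_s|^d)$ onto $D_s\subset D_0$. By (J3), for $y,y'\in D_0$,
\begin{equation}\label{lip}
|R^s(y)-R^s(y')|\le\frac1{|\tau_{s+1}|}\Bigl(\frac{\max(|y|,|y'|)}{|w_s|}\Bigr)^{d-1}|y-y'| .
\end{equation}
The point $0$ is periodic but not fixed under $R^s$. Hence $|\tau_{s+1}|=1$. In the coordinate $x=y/w_s$, the map $R^s\colon D_0\to D_0$ thus reduces to a polynomial
\[
P(x)=1+\gamma x^d,\qquad\gamma\in\C^*,
\]
for which $0$ is periodic, of exact period $k$ say. By \eqref{lip}, $R^{sk}$ maps $\{|y|<|w_s|\}$ into itself and strictly decreases distances there. So $w_{sk}=0$. Since $D_1,\dots,D_{s-1}$ avoid $0$, it follows that $\nu=sk$.

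Let $0\le j<k$ and $1\le i\le s$. The map $R^{i-1}$ is a similarity on $D_1$, and $D_1$ contains both $w_1$ and $w_{js+1}$. Hence $\tau_{js+i}\sim\tau_{js+1}\tau_i$. Also, by the chain rule,
\[
\frac1{\tau_{js+1}}=(R^{js})'(w_s)\,\frac{(R^{s-1})'(w_1)}{(R^{s-1})'(w_{js+1})}\equiv(P^j)'(1)\ne0 .
\]
Thus $|S_{js+i}|<1$ for $m<i\le s$. For $i\le m$ we have $w_{js+i-1}\equiv w_{i-1}$, so $l_{js+i-1}=q$. Therefore
\[
S\equiv C\sum_{j=0}^{k-1}\frac1{(P^j)'(1)} .
\]
This is nonzero by \eqref{first} and Lemma~\ref{trans}(c). The proof of Proposition~\ref{punct} is complete. \qed

\section{Proof of Theorem~\ref{B}}

Let $Y\cong\PP^{2d-1}$ be the space of pairs $[A:B]$ of polynomials $A=\sum_{j\le d}a_jz^j$ and $B=\sum_{j\le d}b_jz^j$ with $a_{d-1}=b_{d-1}=0$. Let $Y^\circ$ be the open subset where $A/B$ has degree $d$. Every map in $Y^\circ$ has a critical point at $\infty$. Conversely, if $\infty$ is critical for a map of degree $d$, then $(a_{d-1},b_{d-1})$ is proportional to $(a_d,b_d)$, and conjugation by a translation brings the map into $Y^\circ$. So the variety in Theorem~\ref{B} is the image of $\PGL_2(\C)\times H$, where
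\[
H=\{f\in Y^\circ:\ \infty\text{ has exact period }n\}.
\]
It suffices to show that $H$ is irreducible. For $n=1$ it is given by $b_d=0$, so assume $n\ge2$. By Lemma~\ref{smooth}(a), $H$ is a closed subvariety of $Y^\circ$ of pure codimension one.

Let $H_0\subset H$ consist of the maps of the form $M(z^d)$. It is connected: for $n=2$ by the description in Section~\ref{sec2}, and for $n\ge3$ because it is the image of $V_{d,n}\times\C^*$. The set $Y^\circ$ is invariant under postcomposition by M\"obius maps, so by Lemma~\ref{smooth}(b), $H$ is smooth at every point of $H_0$. Hence only one irreducible component of $H$ meets $H_0$.

It remains to show that every component meets $H_0$. The closure of a component is a hypersurface in $Y$, so it meets the projective line
\[
f_s=[\,sz^d:z^d-1\,],\qquad s\in\PP^1 .
\]
For $s\ne0,\infty$, the map $f_s$ has the form $M(z^d)$. So we need only check that $f_0$ and $f_\infty$ are not in the closure of $H$.

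Maps close to $f_0=[0:z^d-1]$ send $\infty$ and the disc $|z|\le\frac12$ into that disc, so $\infty$ is not periodic. Maps close to $f_\infty=[z^d:0]$ send the disc $\{|z|>1\}\cup\{\infty\}$ into a compact subset of itself. So $\infty$, if periodic, is fixed. This proves Theorem~\ref{B}. \qed

\section{Proof of Corollary~\ref{C}}

(1) By \eqref{unit}, the form $\Omega=r\eta/(z_1\cdots z_{n-1})^{d-1}$ is holomorphic and nowhere zero on $V$. At a puncture, Proposition~\ref{punct} gives
\[
\|\Omega\|<N^{2d-(d-1)(n-1)}\le N^{-(d-1)(n-5)} .
\]
Hence $G\,\Omega$ is holomorphic on $X$ for every polynomial $G(a,r)$ of total degree at most $n-5$.

Suppose that $\pi\colon X\to\PP^1$ has degree $k\le n-4$. A general fibre consists of $k$ distinct points of $V$. Choose a product $G$ of $k-1$ affine linear functions that vanishes at exactly $k-1$ of these points. Then the trace $\pi_*(G\,\Omega)$ is a nonzero holomorphic $1$-form on $\PP^1$, which is impossible. So the gonality is at least $n-3$.

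The curve $X$ is defined over $\Q$, and it is geometrically irreducible by Theorem~\ref{A}. Frey \cite{Frey}, using a theorem of Faltings, proved that if such a curve has infinitely many points of degree at most $e$ over a number field, then its gonality is at most $2e$. This gives the second assertion.

\smallskip
(2) Let $b_n$ be the number of type II hyperbolic components of exact period $n$, that is, the number of points of $V_{2,n}$ with both critical points in the same cycle. Let $c_n\le2^{n-1}$ be the number of polynomials $z^2+v$ for which $0$ has exact period $n$. Kiwi \cite{K25} proved that $\chi(V_{2,n})=\frac23c_n-b_n$ for $n\ge3$. The punctures are the branches of a plane curve of degree $c_n/3$ along two lines \cite{KR,K25}, so there are at most $\frac23c_n$ of them. Since $X_{2,n}$ is connected, its genus is $\frac12b_n+O(2^n)$.

By \cite[Theorem 1.2]{KR},
\[
\sum_{k\mid n,\ k\ge3}\frac nk\,b_k=\frac7{36}n2^n-\frac12\sum_{3\le q\le j\le n-q}\phi(q)\nu_q(j)\nu_q(n-j)+O(2^n),
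\]
where $\nu_q(j)=2^{j-1}/(2^q-1)+O(1)$ uniformly. The proper divisors of $n$ contribute $O(n2^{n/2})$ to the left side. For $q\le n/2$,
\[
\sum_{j=q}^{n-q}\nu_q(j)\nu_q(n-j)=\frac{n2^{n-2}}{(2^q-1)^2}+O(q\,2^{n-2q}+n).
\]
Summing over $q$ gives
\[
b_n=\Bigl(\frac7{36}-\frac18\sum_{q\ge3}\frac{\phi(q)}{(2^q-1)^2}\Bigr)n2^n+O(2^n),
\]
and (2) follows. \qed

\begin{thebibliography}{99}

\bibitem{AK} M. Arfeux and J. Kiwi, \emph{Irreducibility of periodic curves in cubic polynomial moduli space}, arXiv:2012.14945.

\bibitem{BEK} X. Buff, A. Epstein and S. Koch, \emph{Rational maps with a preperiodic critical point}, arXiv:1806.11221.

\bibitem{DH} A. Douady and J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.

\bibitem{DH93} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

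\bibitem{E99} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, Stony Brook IMS preprint, 1999.

\bibitem{E00} A. Epstein, \emph{Bounded hyperbolic components of quadratic rational maps}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem{Frey} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. 85 (1994).

\bibitem{K14} J. Kiwi, \emph{Puiseux series dynamics of quadratic rational maps}, Israel J. Math. 201 (2014).

\bibitem{K25} J. Kiwi, \emph{Asymptotics of transversality in periodic curves of quadratic rational maps}, arXiv:2501.13738.

\bibitem{KR} J. Kiwi and M. Rees, \emph{Counting hyperbolic components}, J. London Math. Soc. 88 (2013).

\bibitem{M93} J. Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).

\bibitem{Mbook} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

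\bibitem{Ram} R. Ramadas, \emph{Moduli spaces of quadratic maps: arithmetic and geometry}, arXiv:2205.07349.

\bibitem{RS} R. Ramadas and R. Silversmith, \emph{Equations at infinity for critical-orbit-relation families of rational maps}, arXiv:2008.10095.

\bibitem{Rees} M. Rees, \emph{Views of parameter space: Topographer and Resident}, Ast\'erisque 288 (2003).

\bibitem{St} J. Stimson, \emph{Degree two rational maps with a periodic critical point}, Ph.D. thesis, University of Liverpool, 1993.

\end{thebibliography}

\end{document}
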